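# Langlands duality for the singular support of automorphic sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary D-module on $\mathrm{Bun}_G$, we prove that the maximal nilpotent orbits in its singular support are the maximal orbits carrying a nonzero Fourier coefficient. The geometric Langlands equivalence matches them with the Arthur filtration by Lusztig–Spaltenstein duality. This settles, for D-modules, Lysenko's conjectures relating these three invariants, and the expectation of Færgeman–Raskin that anti-temperedness is equivalent to irregular singular support. We also show that the singular support detects every step of the Arthur filtration, including the non-special ones.

## 1. Results

Let $X$ be a smooth connected projective curve over $\mathbb C$ with canonical bundle $\Omega$. Let $G$ be a connected reductive group with dual group $\check G$. We identify $\mathfrak g$ and $\check{\mathfrak g}$ with their duals. Nilpotent orbits are ordered by closure. Let $d$ be the order-reversing duality of Lusztig–Spaltenstein and Barbasch–Vogan, from orbits in $\mathfrak g$ to orbits in $\check{\mathfrak g}$.

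We write $D(\mathrm{Bun}_G)$ for the DG category of all D-modules. No coherence, holonomicity or boundedness is assumed.

For a nilpotent orbit $\mathbb O\subset\mathfrak g$, fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f\in\mathbb O$, and let $\mathfrak g=\bigoplus\mathfrak g_j$ be the grading by $h$. Let $P,M,U,V$ be the connected subgroups with Lie algebras $\mathfrak g_{\ge0},\mathfrak g_0,\mathfrak g_{\ge1},\mathfrak g_{\ge2}$.

### 1.1 Three invariants

**Singular support.** For $F\in D(\mathrm{Bun}_G)$, let $SS(F)$ be the union of the characteristic varieties of the coherent submodules of the $H^i(F)$ over quasi-compact open substacks. Its points are Higgs bundles $(\mathcal E,\phi)$. The subcategory $\mathrm{Shv}_{\mathrm{Nilp}}$ consists of the $F$ for which all these $\phi$ are nilpotent.

Put $\mathfrak S_{\mathbb O}=G\cdot(f+\mathfrak g^e)$. This is an open cone, consisting of the $\xi$ with $f\in\overline{G\cdot\mathbb C^\times\xi}$. We say that $\phi$ *dominates* $\mathbb O$ if its generic value lies in $\mathfrak S_{\mathbb O}$. For nilpotent $\phi$, this means that its generic orbit is $\ge\mathbb O$.

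**Fourier coefficients.** The group $P$ acts on $\mathfrak g_2=\mathfrak g_{\ge2}/\mathfrak g_{\ge3}$ through $M$. An *$\mathbb O$-datum* is a $P$-bundle $\mathcal P$ with a section $\psi$ of $(\mathfrak g_2^*)_{\mathcal P}\otimes\Omega$ lying generically in the open orbit $Mf\subset\mathfrak g_{-2}=\mathfrak g_2^*$. By Serre duality, $\psi$ is a function on the stack of torsors under the twisted form $V_{\mathcal P}$. Put
$$\mathrm{coeff}_{\mathcal P,\psi}(F)=C_{\mathrm{dR}}(\mathrm{Bun}_{V_{\mathcal P}},\,\iota^!F\otimes e^{-\psi}),\qquad \iota:\mathrm{Bun}_{V_{\mathcal P}}\to\mathrm{Bun}_G .$$
Since non-holonomic modules are not detected at closed points, we allow data over algebraically closed extensions of $\mathbb C$ of finite transcendence degree. These fields are abstractly isomorphic to $\mathbb C$, so our results apply over them too.

**The Arthur filtration.** Let $\mathbb L_G:D(\mathrm{Bun}_G)\simeq\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{LS}_{\check G})$ be the geometric Langlands equivalence [GLC]. An orbit $\check{\mathbb O}\subset\check{\mathfrak g}$ defines the subcategory $\mathrm{IndCoh}_{\le\check{\mathbb O}}$ of objects with coherent singular support in the closure of $\check{\mathbb O}$ [AG]. Its inclusion has a continuous right adjoint. Let $\Gamma_{\check{\mathbb O}}$ be the resulting projector on $D(\mathrm{Bun}_G)$. For example, $\Gamma_0F$ is the tempered part of $F$.

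### 1.2 The theorems

**Theorem A.** *For $F\in D(\mathrm{Bun}_G)$ and a nilpotent orbit $\mathbb O\subset\mathfrak g$, the following are equivalent.*

- *(a) Some Higgs field in $SS(F)$ dominates $\mathbb O$.*
- *(b) $F$ has a nonzero Fourier coefficient for some orbit $\mathbb O'\ge\mathbb O$.*
- *(c) $\Gamma_{d(\mathbb O)}F\ne0$.*

*If $F\in\mathrm{Shv}_{\mathrm{Nilp}}$, the datum in (b) can be chosen over $\mathbb C$.*

The image of $d$ consists of the special orbits. The other orbits are detected by the way Higgs fields degenerate at a point.

Fix $x\in X$ with coordinate $t$ and an Iwahori subgroup $\mathbf I\subset G[[t]]$. Let $W_a$ be the non-extended affine Weyl group and put $G((t))^\circ=\mathbf IW_a\mathbf I$. Let $\mathbf P_J\supset\mathbf I$ be a standard parahoric, with reductive quotient $L_J$ and Weyl group $W_J$. For a suitable rational coweight $\lambda$, the Lie algebra of $\mathbf P_J$ consists of the $\gamma$ for which
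$$\bar\gamma=\lim_{t\to0}\mathrm{Ad}(t^\lambda)\gamma$$
exists. The map $\gamma\mapsto\bar\gamma$ is the projection to $\mathfrak l_J\subset\mathfrak g$.

Near $x$, write a Higgs field as $\phi=\gamma\,dt/t$ with $\gamma\in t\mathfrak g[[t]]$. A *$J$-residue* of $\phi$ is an element $\bar\gamma'$, where $\gamma'\in\mathrm{Lie}\,\mathbf P_J$ is $G((t))^\circ$-conjugate to $\gamma$. Residues are nilpotent, as one sees by evaluating invariant polynomials. Let $R_J(F)\subset\mathfrak l_J$ be the closure of the set of $J$-residues of all fields in $SS(F)$.

Sommers duality, recalled in §2.1, attaches an orbit $d_S(L_J,r)\subset\check{\mathfrak g}$ to each nilpotent $r\in\mathfrak l_J$. Every nilpotent orbit of $\check{\mathfrak g}$ arises in this way.

**Theorem B.** *For every $F$, $x$, $J$ and nilpotent $r\in\mathfrak l_J$,*
$$r\in R_J(F)\iff\Gamma_{d_S(L_J,r)}F\ne0 .$$

**Corollary C.**

1. *Let $Z$ be a closed union of nilpotent orbits. An object of $\mathrm{Shv}_{\mathrm{Nilp}}$ has no Fourier coefficients for orbits outside $Z$ if and only if all fields in its singular support take values in $Z$.*
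2. *For any $F$, the maximal orbits carrying a nonzero Fourier coefficient are special.*
3. *Let $\mathcal K_{\mathbb O}$ be the category of objects with no Fourier coefficients for orbits $\ge\mathbb O$. Then $\mathbb L_G$ induces an equivalence*
$$D(\mathrm{Bun}_G)/\mathcal K_{\mathbb O}\simeq\mathrm{IndCoh}_{\le d(\mathbb O)}(\mathrm{LS}_{\check G}).$$
4. *A D-module is anti-tempered if and only if every field in its singular support is everywhere irregular.*
5. *For every $\check{\mathbb O}$, the kernel of $\Gamma_{\check{\mathbb O}}$ is closed under truncations and under subquotients in the heart.*

Statements 1, 3 and 4 restate Theorem A. Statement 2 holds because an orbit and the smallest special orbit above it have the same dual. Statement 5 follows from Theorem B.

### 1.3 Previous work

The model for (a)⇔(b) is the theorem of Mœglin–Waldspurger for $p$-adic groups [MW]. The model for (b)⇔(c) is Jiang's conjecture on automorphic forms [Ji]. Dhillon and Færgeman [DF] proved an analogue of the former for nilpotent categorical representations of the finite-dimensional group $G$. They note that their methods do not address the global problem.

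Statements 1 and 2 of Corollary C were conjectured by Lysenko [Ly, §2.1]. Statement 3 is his main conjecture [Ly, §2.2], with one amendment. He forms the quotient using the special orbits strictly below $\mathbb O$, whereas the kernel is described by the orbits not above $\mathbb O$. The two agree when $\mathbb O$ is comparable with every special orbit. Remark 9 compares normalizations.

To my knowledge, only the two extreme cases were known.

- For the regular orbit, Færgeman and Raskin [FR] proved Theorem A on $\mathrm{Shv}_{\mathrm{Nilp}}$. For all D-modules they proved (b)⇔(c)⇒(a) and expected the converse. Related microlocal results for this orbit are in [NT] and [Ta].
- Færgeman [Fa] treated the opposite end, matching the quotient by lisse sheaves with the irregular part of the spectral category.

What is new here is Theorem A for all orbits and all D-modules, and Theorem B. We do not treat $\ell$-adic sheaves in positive characteristic.

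Sections 3–5 express both sides of Theorem B in terms of convolution with tilting sheaves. The use of parahorics and Sommers duality is suggested by the $p$-adic theory [BM, CMO]. Sections 6–7 treat Fourier coefficients using the Kazhdan filtration, as in [Gi], and a minimal degree argument. The shifted conormal picture there comes from [FR, NT].

## 2. Known results that we use

### 2.1 Cells

For $w\in W_a$, put $C'_w=\sum_yP_{y,w}(1)\,y\in\mathbb Z[W_a]$, where $P_{y,w}$ are the Kazhdan–Lusztig polynomials. Write $v\preceq w$ if $C'_w$ occurs in some product $C'_aC'_vC'_b$. The equivalence classes are the two-sided cells, and $1$ is the smallest element. We use the same notation in $W_J$, whose longest element is $w_J$.

Let $L=L_J$ and let $B\subset L$ be the image of $\mathbf I$. Let $\mathsf U=\Gamma(B\backslash L,D)$, the quotient of $U(\mathfrak l)$ at the trivial central character. Let $IC_v$ be the simple D-module of the Schubert cell of $v\in W_J$, and put
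$$I_w=\mathrm{Ann}_{\mathsf U}\,\Gamma(IC_{w^{-1}w_J}).$$
By Duflo's theorem, these are all the prime ideals of $\mathsf U$. By Joseph's theorem, the associated variety $AV(\mathsf U/I_w)$ is the closure of a nilpotent orbit $\mathbb O^w\subset\mathfrak l$.

For nilpotent $r\in\mathfrak l$, take the Springer representation of the Lusztig–Spaltenstein dual of $L\cdot r$ and apply truncated induction to the Weyl group of $G$. The result is the Springer representation of an orbit in $\check{\mathfrak g}$, denoted $d_S(L,r)$ [So]. It is unchanged if $L\cdot r$ is replaced by the smallest special orbit above it.

- **(C1)** The $\mathbb O^w$ are exactly the special orbits of $\mathfrak l$. One has $v\preceq w$ in $W_J$ if and only if $\mathbb O^v\le\mathbb O^w$ [BV].
- **(C2)** Lusztig's map $w\mapsto\check{\mathbb O}_w$ is a bijection from the two-sided cells of $W_a$ to the nilpotent orbits of $\check{\mathfrak g}$. Every cell meets some $W_J$, and $\check{\mathbb O}_w=d_S(L_J,\mathbb O^w)$ for $w\in W_J$ [Lu, §§4, 6]. One has $v\preceq w$ if and only if $\check{\mathbb O}_w\le\check{\mathbb O}_v$ [B2].
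- **(C3)** $d_S(L_J,r)\le d(G\cdot r)$, with equality when $L_J=G$ [So; Ac, §2].

By (C1) and (C2), $d_S(L_J,r)$ is order-reversing in the orbit of $r$.

### 2.2 Tilting sheaves

Let $\mathbf I^0$ be the pro-unipotent radical of $\mathbf I$. Subscripts on $\mathrm{Bun}$ denote level structures at $x$. Let $\mathcal M\subset D(\mathrm{Bun}_{\mathbf I^0})$ be the subcategory generated under colimits by pullbacks from $\mathrm{Bun}_{\mathbf I}$. Objects of its heart are unions of finite extensions of such pullbacks, so their singular supports may be viewed in $T^*\mathrm{Bun}_{\mathbf I}$.

The monodromic affine Hecke category acts on $\mathcal M$. It contains indecomposable cofree tilting objects $\Xi_w$ for $w\in W_a$, with the following properties ([BY], [Yu], and [DLYZ, §5] for the cofree form).

- **(T1)** $\Xi_w$ has a flag by standard objects $\Delta_y$ and a flag by costandard objects $\nabla_y$, with multiplicities $P_{y,w}(1)$. The unit is $\Xi_1$, and the dual of $\Xi_w$ is $\Xi_{w^{-1}}$. The product $\Xi_v\star\Xi_w$ is a sum of objects $\Xi_u$, with the multiplicities of $C'_u$ in $C'_vC'_w$.
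- **(T2)** Let $\delta\in D(\mathbf I^0\backslash\mathrm{Gr}_G)$ be the delta sheaf at the base point. Then $T_w=\Xi_w\star\delta$ is the indecomposable tilting perverse sheaf indexed by $w$ if $w$ is minimal in its coset modulo the finite Weyl group. Otherwise it is zero.

The functor $\Xi_w\star-$ is **t-exact** on all monodromic D-modules. Indeed, $\nabla_y\star-$ is right t-exact, being a smooth pullback followed by an affine pushforward. Its inverse $\Delta_{y^{-1}}\star-$ is therefore left t-exact. Now use the two flags.

### 2.3 Derived Satake

Let $\mathsf A=\mathrm{Sym}(\check{\mathfrak g}[-2])$. Perfect $\check G$-equivariant $\mathsf A$-modules are monoidally equivalent to constructible spherical complexes on $\mathrm{Gr}_G$ [BF]. Thus the rigid category $\mathsf A\text{-mod}^{\check G}$ acts on $D(\mathrm{Bun}_G)$ by Hecke functors at $x$, and on $D(\mathbf I^0\backslash\mathrm{Gr}_G)$ from the right.

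The functor $\mathbb L_G$ respects the Hecke action [GLC, II], and this action computes coherent singular support [AG, §12.8]. Hence, for every $x$,
$$\Gamma_{\check{\mathbb O}}F=\mathsf A_{\check{\mathbb O}}\star F,$$
where $\mathsf A_{\check{\mathbb O}}$ is the local cohomology of $\mathsf A$ along the closure of $\check{\mathbb O}$.

Let $E_w=\underline{\mathrm{Hom}}(\delta,T_w)\in\mathsf A\text{-mod}^{\check G}$ be the inner Hom. By adjunction it is the $*$-average of $T_w$ from $\mathbf I^0$ to $G[[t]]$, so it is perfect.

- **(S)** The support of $E_w$ lies in the closure of $\check{\mathbb O}_w$, with equality for at least one $w$ in each two-sided cell.

This is Bezrukavnikov's theorem proving Humphreys' conjecture [B1, §3.2]. To translate, let $\mathcal R$ be the Satake sheaf of the regular representation. Then $H^*(E_w)=\mathrm{Ext}^*(\delta,T_w\star\mathcal R)$, and $\mathsf A$ acts through its quotient $\mathrm{Ext}^*(\delta,\mathcal R)$, the ring of functions on the nilpotent cone. The equivalence of [ABG] identifies this module with the cohomology of the small quantum group with coefficients in a tilting module.

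## 3. The Arthur filtration and tilting sheaves

Write $\tilde F=\delta\star F\in\mathcal M$ for the pullback of $F$.

**Proposition 1.** *For $w\in W_a$, one has $\Gamma_{\check{\mathbb O}_w}F=0$ if and only if $\Xi_w\star\Xi_v\star\tilde F=0$ for all $v\in W_a$.*

*Proof.* By (T1), the second condition says that $T_u\star F=0$ for all $u\succeq w$. Let $\check Z$ be the closure of $\check{\mathbb O}_w$, and consider the triangle $\mathsf A_{\check{\mathbb O}_w}\to\mathsf A\to\mathsf A'$.

Suppose that $\Gamma_{\check{\mathbb O}_w}F=0$, and let $u\succeq w$. By duality,
$$\underline{\mathrm{Hom}}(T_u,T_u)=\underline{\mathrm{Hom}}(\delta,\Xi_{u^{-1}}\star\Xi_u\star\delta)$$
is a sum of objects $E_z$ with $z\succeq w$. By (S) and (C2), it is supported on $\check Z$. Since $T_u$ is compact and $\mathsf A\text{-mod}^{\check G}$ is rigid,
$$\underline{\mathrm{Hom}}(T_u,T_u\star\mathsf A')=\underline{\mathrm{Hom}}(T_u,T_u)\otimes_{\mathsf A}\mathsf A'=0 .$$
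So $T_u$ is a retract of $T_u\star\mathsf A_{\check{\mathbb O}_w}$. It follows that $T_u\star F$ is a retract of $T_u\star\Gamma_{\check{\mathbb O}_w}F=0$.

Conversely, choose $u$ in the cell of $w$ such that $E_u$ has support $\check Z$. Averaging $T_u\star F=0$ gives $E_u\star F=0$. It suffices to show that $E_u$ generates all modules supported on $\check Z$ as a localizing tensor ideal. Equivalently, we need $E_u^\vee\otimes N\ne0$ for each nonzero $N$ supported on $\check Z$.

Such an $N$ has nonzero derived fibre at the graded residue field of a minimal prime of its support. The perfect module $E_u^\vee$ also has nonzero fibre there. The Künneth formula concludes the proof. ∎

## 4. Tilting sheaves and the moment map

Fix $J$ and use the notation of §2.1. Let $Y\to\mathrm{Bun}_{\mathbf P_J}$ be the natural $L$-torsor, so that $\mathrm{Bun}_{\mathbf I}=B\backslash Y$. A covector on $Y$ is a Higgs field $\gamma\,dt/t$ with $\gamma\in\mathrm{Lie}\,\mathbf P_J$. The moment map $\mu:T^*Y\to\mathfrak l$ sends it to $\bar\gamma$.

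We use the following theorem of Losev [Lo, Theorem 1.1(1)]. Let $\mathcal A$ be a non-negatively filtered algebra whose associated graded is commutative and finitely generated. Assume that its spectrum has finitely many symplectic leaves, all with finite algebraic fundamental group. Then for a simple module $\mathsf N$, the variety $AV(\mathcal A/\mathrm{Ann}\,\mathsf N)$ is the closure of a leaf that meets $AV(\mathsf N)$.

**Lemma 2.** *Let $\mathsf V$ be a smooth affine variety and $Z\subset\mathfrak l$ a closed union of nilpotent orbits. Let $\mathsf N$ be a finitely generated $\mathsf U\otimes D(\mathsf V)$-module whose associated variety for the order filtration lies in $Z\times T^*\mathsf V$. Then $AV(\mathsf U/\mathrm{Ann}_{\mathsf U}\mathsf N)\subset Z$.*

*Proof.* Pushing forward along a closed embedding, we may assume $\mathsf V=\mathbb A^n$.

First let $\mathsf N$ be simple, with generator $m$. Choose homogeneous generators of the ideal of $Z$. A power of each is the principal symbol of an operator killing $m$. Now refilter the algebra by
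$$\deg\mathfrak l=c,\qquad\deg x_i=1,\qquad\deg\partial_i=c-1 .$$
For $c\gg0$, these finitely many symbols do not change. So the new associated variety also lies in $Z\times\mathbb A^{2n}$. The leaves are products of nilpotent orbits with $\mathbb A^{2n}$, and every two-sided ideal has the form $I\otimes D(\mathbb A^n)$. Losev's theorem gives the claim.

In general, $\mathsf U$ has finite length as a bimodule, so there is a smallest ideal $I$ with $AV(\mathsf U/I)\subset Z$. It satisfies $I^2=I$. If $I\mathsf N\ne0$, this module has a simple quotient, which is killed by $I$ by the first case. Then $I^2\mathsf N\ne I\mathsf N$, a contradiction. ∎

**Proposition 3.** *For $N\in\mathcal M$,*
$$\overline{L\cdot\mu(SS(N))}=\bigcup_{w\in W_J,\ \Xi_w\star N\ne0}\overline{\mathbb O^w}.$$

*Proof.* Both sides are local over $\mathrm{Bun}_{\mathbf P_J}$. By t-exactness, both are compatible with passing to cohomology sheaves, extensions and unions. So we may assume that $N$ is a coherent $B$-equivariant module on an $L$-stable open part of $Y$.

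Let $\mathsf V\to Y$ be a smooth affine chart and $a:L\times\mathsf V\to Y$ the action map. The pullback $a^*N$ descends to $B\backslash L\times\mathsf V$. By Beilinson–Bernstein, it is the localization of a finitely generated $\mathsf U\otimes D(\mathsf V)$-module $\mathsf N$. Put $I=\mathrm{Ann}_{\mathsf U}\mathsf N$.

Let $Z\subset\mathfrak l$ be the closed invariant set generated by the image of $SS(a^*N)$ under the Springer map on the first factor. Since $a^*N$ is generated by sections killed by $I$, we have $Z\subset AV(\mathsf U/I)$. Conversely, $\mathrm{gr}\,\mathsf N$ embeds in $\Gamma(\mathrm{gr}\,a^*N)$, which is finitely generated and supported in $Z\times T^*\mathsf V$ because the Springer map is proper. Lemma 2 therefore gives $Z=AV(\mathsf U/I)$. As $a$ is smooth, the union of these sets $Z$ over all charts is the left side of the proposition.

Let $\Phi_w=\Xi_w\star\mathrm{Loc}(-)$, an exact functor from $\mathsf U$-modules to monodromic D-modules on $L$. Convolution commutes with $a^*$ and with forgetting the $D(\mathsf V)$-action. So $\Xi_w\star N=0$ if and only if $\Phi_w(\mathsf N)=0$ for all charts. It remains to prove
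$$AV(\mathsf U/I)=\bigcup_{\Phi_w(\mathsf N)\ne0}\overline{\mathbb O^w}.\tag{1}$$

The functor $\Phi_w$ preserves sums. It also preserves products, since it has a left adjoint: convolve with $\Xi_{w^{-1}}$ and take the maximal $B$-equivariant quotient. Now $\mathsf N$ is a quotient of a sum of copies of $\mathsf U/I$, and $\mathsf U/I$ embeds in a product of copies of $\mathsf N$. Hence the vanishing of $\Phi_w$ on a module depends only on its annihilator. Since $I$ contains a product of primes containing $I$, we get
$$\Phi_w(\mathsf N)\ne0\iff\Xi_w\star IC_{u^{-1}w_J}\ne0\ \text{ for some $u$ with }I_u\supset I.$$

The perverse sheaf $\Xi_w\star IC_v$ has finite length. Its class in $\mathbb Z[W_J]$ is $C'_wC_v$, where
$$C_v=\sum_y(-1)^{\ell(v)-\ell(y)}P_{y,v}(1)\,y.$$
Let $\tau$ denote the coefficient of $w_J$. The inversion formula [KL1, Theorem 3.1] says that
$$\tau(C'_wC_{u^{-1}w_J})=\delta_{w,u}.$$
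So this product is nonzero for $w=u$. If it is nonzero for some $w$, then $\tau(zC'_wC_{u^{-1}w_J})\ne0$ for some $z\in W_J$. Then $C'_u$ occurs in $zC'_w$, so $w\preceq u$ and $\mathbb O^w\le\mathbb O^u$.

Since $AV(\mathsf U/I)$ is the union of the $\overline{\mathbb O^u}$ with $I_u\supset I$, this proves (1). ∎

## 5. Propagation of singular support and the duality theorem

Let $\pi:Y\to Y'$ be a $\mathbb P^1$-bundle of smooth varieties. The pullbacks of a covector $q\in T^*Y'$ form a projective line $\ell_q\subset T^*Y$.

**Lemma 4.** *Let $N$ be a coherent D-module on $Y$. If $q\in SS(\pi_*N)$, then $\ell_q$ meets $SS(N)$. If $\ell_q$ meets $SS(N)$ without being contained in it, then $q\in SS(\pi_*N)$.*

*Proof.* Let $H\subset T^*Y$ be the hypersurface swept out by the lines, and let $\varpi:H\to T^*Y'$ be the projection. A good filtration on $N$ gives a spectral sequence of coherent sheaves on $T^*Y'$ converging to $\mathrm{gr}\,H^*(\pi_*N)$. Up to a line bundle twist, it starts from
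$$R\varpi_*(\mathrm{gr}\,N\otimes^L\mathcal O_H).$$
This proves the first assertion.

For the second, restrict to a neighbourhood of $q$ over which $SS(N)\cap H$ is finite. By Gabber's involutivity theorem, a component of $SS(N)$ contained in $H$ is a union of lines. So no such component meets the preimage of this neighbourhood.

Let $\eta'$ be the generic point of a component of $\varpi(SS(N)\cap H)$ through $q$. Each point $\eta$ of $SS(N)\cap H$ above $\eta'$ is a generic point of that intersection. Thus $(\mathrm{gr}\,N)_\eta$ has dimension one, and the equation of $H$ is a parameter for it. The Euler characteristic of $(\mathrm{gr}\,N\otimes^L\mathcal O_H)_\eta$ is the multiplicity of this parameter, which is positive.

So the alternating sum of lengths at $\eta'$ is positive on the first page, and hence on the last. Therefore $\eta'$, and with it $q$, lies in $SS(\pi_*N)$. ∎

**Proposition 5.** *The set $\Lambda=\bigcup_{v\in W_a}SS(\Xi_v\star\tilde F)$ consists of all points of $T^*\mathrm{Bun}_{\mathbf I}$ obtained from points of $SS(F)$ by regluing the bundle at $x$ by an element of $G((t))^\circ$, keeping the Higgs field on $X\setminus x$.*

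*Proof.* For a simple reflection $s$, call the lines of $\pi_s:\mathrm{Bun}_{\mathbf I}\to\mathrm{Bun}_{\mathbf P_s}$ the $s$-lines. We claim that for $N\in\mathcal M$,
$$SS(N)\cup SS(\Xi_s\star N)=SS(N)\cup\bigcup\{s\text{-lines meeting }SS(N)\}.\tag{2}$$
As before, we may assume that $N$ is coherent and $\mathbf I$-equivariant. Up to shifts, both $\Xi_s\star N$ and $\pi_s^!\pi_{s*}N$ are extensions of $N$ and $\nabla_s\star N$. So the left side of (2) equals $SS(N)\cup SS(\pi_s^!\pi_{s*}N)$, and Lemma 4 proves (2).

By (T1) and (2), $\Lambda$ is the smallest set that contains $SS(\tilde F)$ and contains every $s$-line it meets, for all $s$. Moving along a line is a regluing of the stated kind.

Conversely, any such regluing is a chain of lines, by an argument from [KL2]. A covector has the form $\gamma\,dt/t$ with $\gamma\in\mathfrak i^0=\mathrm{Lie}\,\mathbf I^0$. After changing the trivialization, the regluing is by some $w\in W_a$, and $\gamma\in\mathfrak i^0\cap w\mathfrak i^0$. Take a reduced word $w=s_1\cdots s_n$ and put $w_j=s_1\cdots s_j$. The inversion sets of the $w_j$ increase, so $\gamma\in w_j\mathfrak i^0$ for all $j$. The intersection $\mathfrak i^0\cap s_j\mathfrak i^0$ is the pro-nilpotent radical of $\mathrm{Lie}\,\mathbf P_{s_j}$. So the regluings by $w_{j-1}$ and $w_j$ lie on one $s_j$-line. ∎

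**Proof of Theorem B.** Residues are nilpotent, so each can be conjugated by $L_J$ into the image of $\mathfrak i^0$. By Proposition 5, $R_J(F)$ is therefore the closure of $L_J\cdot\mu(\Lambda)$. Apply Proposition 3 to each $\Xi_v\star\tilde F$, and then apply Proposition 1. This gives
$$R_J(F)=\bigcup_{w\in W_J,\ \Gamma_{\check{\mathbb O}_w}F\ne0}\overline{\mathbb O^w}.$$

If $r\in\overline{\mathbb O^w}$ for such a $w$, then $\check{\mathbb O}_w\le d_S(L_J,r)$, so $\Gamma_{d_S(L_J,r)}F\ne0$.

Conversely, choose $w$ such that $\mathbb O^w$ is the smallest special orbit above $r$. Then $\check{\mathbb O}_w=d_S(L_J,r)$. If $\Gamma_{\check{\mathbb O}_w}F\ne0$, then $r\in\overline{\mathbb O^w}\subset R_J(F)$. ∎

**Proof of (a)⇔(c) in Theorem A.** Assume (c). By Theorem B with $\mathbf P_J=G[[t]]$, some $\phi\in SS(F)$ has a residue in $\mathfrak S_{\mathbb O}$. This residue is a limit of conjugates of $\gamma$, and $\mathfrak S_{\mathbb O}$ is an open invariant cone. So $\phi$ dominates $\mathbb O$.

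Assume (a), and choose $x$ with $\phi(x)\in\mathfrak S_{\mathbb O}$. The map $G\times(f+\mathfrak g^e)\to\mathfrak g$ is smooth, so in a suitable trivialization $\gamma\in t(f+\mathfrak g^e[[t]])$. Since $\mathfrak g^e\subset\mathfrak g_{\ge0}$,
$$\lim_{t\to0}\mathrm{Ad}(t^{h/2})\gamma=f .$$
An element of $W_a$ moves $h/2$ into the closed fundamental alcove. Hence $\phi$ has a $J$-residue $r\in\mathbb O$ for some $J$. Theorem B and (C3) give (c). ∎

## 6. A lemma on weighted Fourier transforms

Let $Y$ be a smooth affine variety with a $\mathbb G_m$-action. Let $x_1,\dots,x_n$ be homogeneous étale coordinates, of weights $w_i$. Assume that
$$Y_1=\{x_i=0\text{ for }w_i\le0\}$$
is the affine space with coordinates the remaining $x_i$. Fix constants $c_i$, equal to zero unless $w_i=2$. Put
$$(a_i,b_i)=\begin{cases}(x_i,\ \partial_i)&\text{if }w_i\le1,\\ (\partial_i-c_i,\ x_i)&\text{if }w_i\ge2.\end{cases}$$
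Replacing $\partial_i$ by its symbol, we also regard these as functions on $T^*Y$. They define
$$\mathcal L^+=\{a_i=0\text{ for }w_i\ne1\}\ \supset\ \mathcal L=\{a=0\}\ \ni\ p=\{a=b=0\}.$$

**Lemma 6.** *Let $N$ be a finitely generated graded $D(Y)$-module with a graded good filtration.*

*(i) If $SS(N)\cap\mathcal L^+=\emptyset$, the Koszul complex of the operators $(a_i)_{w_i\ne1}$ on $N$ is acyclic.*

*(ii) Let $\mu_1,\dots,\mu_r$ be functions on $T^*Y$ that kill $\mathrm{gr}\,N$, vanish on $\mathcal L$, and have independent differentials at $p$. Suppose that $SS(N)\cap\mathcal L$ lies in a smooth subvariety $\Sigma\ni p$ whose tangent space at $p$ is spanned by their Hamiltonian vector fields. Then the Koszul homology of $a_1,\dots,a_n$ on $N$ is finite-dimensional and concentrated in degree $r$. It is nonzero if and only if $p\in SS(N)$.*

*Proof.* Let $\mathcal D=\bigoplus D_{\le j}\hbar^j$ and $\mathcal N$ be the Rees ring and module. Grade them by weight, with $\hbar$ in degree $2$. In $a_i$ and $b_i$, replace $\partial_i$ by $\hbar\partial_i$. These elements are then homogeneous, and **every $b_i$ has positive degree**. Their only nonzero commutators are $[a_i,b_i]=\pm\hbar$.

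Let $a$ be the sequence in (i) or (ii), and let $H_j$ be its Koszul homology on $\mathcal N$. Since $\hbar-1$ is injective on graded modules, the homology on $N$ is $H_j/(\hbar-1)$.

The sequence $a$ is regular on $\mathcal D$. So $H_j=H_j(\mathcal F/a\mathcal F)$ for a resolution $\mathcal F$ of $\mathcal N$ by finitely generated graded free modules. The quotient $\mathcal D/a\mathcal D$ has a basis of monomials in $\hbar$, the $b_i$, and, in case (i), the $x_i$ of weight one. Hence the grading of $H_j$ is bounded below.

In case (i), the Koszul complex is acyclic modulo $\hbar$. Thus $H_j=\hbar H_j$, and so $H_j=0$.

For (ii), let $\hat{\mathcal D}=\mathbb C[[a,b,\hbar]]$ be the completion of $\mathcal D$ at $p$. It is flat over $\mathcal D$ (see [Lo, §2.5]). The module $\hat{\mathcal N}=\hat{\mathcal D}\otimes_{\mathcal D}\mathcal N$ is $\hbar$-torsion-free, and $\hat{\mathcal N}/\hbar$ is the completion of $\mathrm{gr}\,N$ at $p$. By positivity of degrees, $\hat{\mathcal D}/a\hat{\mathcal D}=\mathbb C[[b,\hbar]]$ is the product of the graded pieces of $\mathcal D/a\mathcal D$. Therefore
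$$H_j(a;\hat{\mathcal N})=\prod_k(H_j)_k.\tag{3}$$
We compute the left side modulo modules killed by a power of $\hbar$.

*Step 1: finiteness.* Renumber so that $\mu_1,\dots,\mu_r,a_{r+1},\dots,a_n$ generate the ideal of $\mathcal L$ at $p$. Then $a_1,\dots,a_r$ kill $\hat{\mathcal N}/(\hbar,a_{>r})\hat{\mathcal N}$, so this module is supported on $\Sigma$. The matrix $(\{\mu_j,b_i\}(p))_{i,j\le r}$ is invertible, so $b_1,\dots,b_r$ are coordinates on $\Sigma$ at $p$. By complete Nakayama, $\hat{\mathcal N}$ is finite over the commutative ring
$$\mathsf R=\mathbb C[[b_{\le r},a_{>r},\hbar]].$$

*Step 2: projectivity.* The operators $\hbar^{-1}a_{\le r}$ and $\hbar^{-1}b_{>r}$ give $\hat{\mathcal N}[\hbar^{-1}]$ a connection in the variables $b_{\le r},a_{>r}$. So its Fitting ideals are stable under the corresponding partial derivatives. A nonzero ideal of $\mathsf R[\hbar^{-1}]$ with this property is the unit ideal. To see this, intersect it with $\mathsf R$, reduce modulo $\hbar$, and differentiate.

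Thus $\hat{\mathcal N}[\hbar^{-1}]$ is projective of some rank $m$. We have $m>0$ exactly when $p\in SS(N)$. The higher Koszul homology of $a_{>r}$ on $\hat{\mathcal N}$ is finite over $\mathsf R$ and vanishes after inverting $\hbar$, so it is killed by a power of $\hbar$.

*Step 3: the remaining directions.* Let $N_0$ be $\hat{\mathcal N}/a_{>r}\hat{\mathcal N}$ modulo its $\hbar$-torsion. It is finite of rank $m$ over $\mathbb C[[b_{\le r},\hbar]]$. By Step 1, $a_iN_0\subset\hbar N_0$ for $i\le r$. So the operators $\pm\hbar^{-1}a_i$ define a flat connection on $N_0$ itself.

Taylor's formula gives $N_0=N_0^\nabla[[b_{\le r}]]$, where the module $N_0^\nabla$ of flat sections is free of rank $m$ over $\mathbb C[[\hbar]]$. By the formal Poincaré lemma, the Koszul homology of the connection is $N_0^\nabla$, in degree $r$. Multiplying the operators by $\hbar$ changes this only by bounded torsion.

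Thus, up to bounded torsion, (3) vanishes for $j\ne r$ and is free of rank $m$ for $j=r$. So $H_j$ has bounded torsion. Its torsion-free quotient is graded and bounded below, hence free over $\mathbb C[\hbar]$. By (3), its rank is $m$ for $j=r$ and $0$ otherwise. Setting $\hbar=1$ proves (ii). ∎

## 7. Fourier coefficients

### 7.1 A chart

Fix an orbit $\mathbb O$, an $M$-bundle $\mathcal P_M$, and a section $\psi$ as in §1.1. We also write $\mathfrak g_j$ for the bundles associated with $\mathcal P_M$. Let $\mathcal U\supset\mathcal V$ be the twists of $U\supset V$.

Choose a quasi-compact open substack of $\mathrm{Bun}_G$ containing the image of $\mathrm{Bun}_{\mathcal U}$. For $n\gg0$, its bundles trivialized along $nx$ form a smooth variety $Y'$. Write $G_n,U_n,V_n$ for the groups of points over $\mathbb C[t]/t^n$.

A trivialization of $\mathcal P_M$ along $nx$ gives a point $y\in Y'$, fixed by $h:\mathbb G_m\to G_n$. We have
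$$T_yY'=\bigoplus_jH^1(X,\mathfrak g_j(-nx)),$$
with the $j$-th summand in weight $j$.

Let $Y_1$ classify $\mathcal U$-torsors trivialized along $nx$. It is an iterated torsor under the summands with $j\ge1$, so it is an affine space with positive weights. By Sumihiro's theorem, $y$ has an invariant affine neighbourhood $Y$. This contains the image of $Y_1$, and $Y_1\to Y$ is a closed embedding by graded Nakayama. Choose homogeneous coordinates at $y$ and shrink $Y$. We are then in the setting of §6.

The coordinates of weight one give the map $Y_1\to H^1(\mathfrak g_1(-nx))$. Its fibre through a $P$-bundle $\mathcal P$ is a $V_n$-torsor over $\mathrm{Bun}_{V_{\mathcal P}}$. By homogeneity, $H^1(\mathfrak g_2(-nx))$ acts on the coordinates of weight two by translations. So there are constants $c_i$ such that, on each fibre, $\psi=\sum_{w_i=2}c_ix_i$ up to a constant.

Consequently, up to a shift, $\mathrm{coeff}_{\mathcal P,\psi}(F)$ is the Koszul complex on $\Gamma(Y,F)$ of the operators
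$$a_i\quad(w_i\ne1),\qquad x_i-x_i(\mathcal P)\quad(w_i=1).\tag{4}$$
This functor has finite cohomological amplitude and commutes with colimits.

By Serre duality, the points of $\mathcal L^+$ are the points of $Y_1$ equipped with a Higgs field satisfying
$$\phi\equiv\psi\pmod{\mathfrak g_{\ge-1}}.$$
We also use the isomorphism [GG, Lemma 2.1]
$$U\times(f+\mathfrak g^e)\xrightarrow{\ \sim\ }f+\mathfrak g_{\ge-1}.\tag{5}$$
It shows that every field in $\mathcal L^+$ dominates $\mathbb O$.

**Proof of (b)⇒(a).** Suppose that no field in $SS(F)$ dominates $\mathbb O$. Then none dominates any $\mathbb O'\ge\mathbb O$. Domination is an open condition, so this persists after extending the ground field. For any $\mathbb O'$-datum we thus have $SS(F)\cap\mathcal L^+=\emptyset$. Apply Lemma 6(i) to the coherent submodules of each $H^i(F)$. By (4), the coefficient vanishes. ∎

### 7.2 Non-vanishing for nilpotent sheaves

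**Proposition 7.** *Let $F\in\mathrm{Shv}_{\mathrm{Nilp}}$, and let $\mathbb O$ be maximal among the generic orbits of fields in $SS(F)$. There is an $\mathbb O$-datum over $\mathbb C$ whose coefficient functor is nonzero on $F$ and is t-exact, up to a shift, on objects with singular support in $SS(F)$.*

*Proof. Step 1: choice of the datum.* Let $(\mathcal E,\phi)\in SS(F)$ have generic orbit $\mathbb O$. The Jacobson–Morozov parabolic of $\phi$ gives a generic reduction of $\mathcal E$ to the parabolic $P^-$ with Lie algebra $\mathfrak g_{\le0}$. This reduction extends over $X$, and $\phi$ lies in $\mathfrak g_{\le-2}\otimes\Omega$. Let $\mathfrak u^-_\phi\subset\mathfrak g_{\mathcal E}$ be the bundle of nilradicals, and put
$$\nu(\phi)=\deg\mathfrak u^-_\phi .$$

Let $\mathcal P_M$ be the induced $M$-bundle, and let $\psi$ be the image of $\phi$ in $\mathfrak g_{-2}\otimes\Omega$. For $j>0$, the map $(\mathrm{ad}\,\psi)^j:\mathfrak g_j\to\mathfrak g_{-j}\otimes\Omega^j$ is generically an isomorphism. Since $\mathfrak g_j=\mathfrak g_{-j}^*$, we get
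$$2\deg\mathfrak g_{-j}\ge-j\,\mathrm{rk}(\mathfrak g_j)\deg\Omega.$$
So $\nu$ is bounded below. **Choose $(\mathcal E,\phi)$ with $\nu$ minimal.**

Conjugate the $P^-$-bundle and its field by $h(s)^{-1}$, and multiply the field by $s^{-2}$. As $s\to0$, this degenerates $(\mathcal E,\phi)$ to $(\mathcal P_M,\psi)$. Characteristic varieties are closed and conical, so $(\mathcal P_M,\psi)\in SS(F)$. It has the same value of $\nu$. We use this datum in §7.1, where it corresponds to the point $p$.

*Step 2: $SS(F)\cap\mathcal L^+\subset U_n\cdot p$.* Let $(\mathcal E',\phi')$ lie in the intersection. It comes with a $P$-reduction. The field $\phi'$ is nilpotent and dominates $\mathbb O$, so by maximality its generic orbit is $\mathbb O$.

The slice $f+\mathfrak g^e$ meets $\mathbb O$ only in $f$. By (5), $\phi'$ is therefore generically $U$-conjugate to $\psi$. So its $P^-$-reduction is generically opposite to the given $P$-reduction. In other words,
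$$\mathfrak u^-_{\phi'}\longrightarrow\mathfrak g_{\mathcal E'}/\mathfrak p$$
is generically an isomorphism. The target has degree $\nu(\psi)$. By minimality, the source has degree at least $\nu(\psi)$. So the map is an isomorphism everywhere.

The two reductions are thus everywhere opposite. They reduce the $P$-bundle to $M$, which trivializes the $\mathcal U$-torsor. In this trivialization, $\phi'$ lies in both $\mathfrak g_{\le-2}$ and $\psi+\mathfrak g_{\ge-1}$, so $\phi'=\psi$. Our point therefore differs from $p$ only in its level structure, by an element of $U_n$.

*Step 3: the symmetry group.* Let $Y_2\subset Y_1$ be the fibre through $y$. The group $U_n$ acts on the base $H^1(\mathfrak g_1(-nx))$ by translations. The kernel $Q$ of this action is the preimage of $H^0(X,\mathfrak g_1)$. Using the exponential map, we see that
$$Q=V_n\cdot H^0(X,\mathcal U).$$
An element of $U_n$ that moves $y$ into $Y_2$ lies in $Q$. By Step 2, it follows that $SS(F)\cap\mathcal L\subset Q\cdot p$.

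The group $Q$ preserves $\psi|_{Y_2}$. Indeed, $V_n$ only changes the level structure, while $H^0(X,\mathcal U)$ acts through conjugation on $\mathcal V$, which is trivial on $\mathfrak g_2$. So the components $\mu_1,\dots,\mu_r$ of the moment map of $Q$ vanish on $\mathcal L$.

Their differentials at $p$ are independent, because the stabilizer of $p$ in $\mathrm{Lie}\,Q$ is zero. To see this, note that an element of the stabilizer is the jet of a global section of $\mathfrak g$ commuting with $\psi$. Such a section lies in $\mathfrak g_{\le0}$, whereas the jet lies in $\mathfrak g_{\ge1}$.

*Step 4: conclusion.* Let $N$ be a coherent module on our open substack with $SS(N)\subset SS(F)$. Its pullback to $Y'$ is strongly $G_n$-equivariant. It therefore has an equivariant good filtration, and the $\mu_j$ kill the associated graded.

Lemma 6(ii) applies with $\Sigma=Q\cdot p$. So the coefficient of $N$ lies in a single degree, independent of $N$. Passing to unions and using finite amplitude gives the t-exactness.

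Finally, some $H^i(F)$ has a coherent submodule $N$ with $p\in SS(N)$. Its coefficient is nonzero, and by exactness it injects into a cohomology group of the coefficient of $F$. ∎

This proves (a)⇒(b), and hence Theorem A, for $F\in\mathrm{Shv}_{\mathrm{Nilp}}$.

### 7.3 Arbitrary D-modules

We finish by the reduction to eigensheaves used in [FR]. Stability under Hecke functors is due to Lysenko [Ly] for constructible sheaves. We include the argument for D-modules.

**Lemma 8.** *The category $\mathcal K_{\mathbb O}$ is stable under the spectral action of $\mathrm{QCoh}(\mathrm{LS}_{\check G})$.*

*Proof.* The category $\mathrm{QCoh}(\mathrm{LS}_{\check G})$ is generated under colimits by objects that act as Hecke functors integrated over powers of $X$ [Ga, §4]. A D-module on $X^m$ vanishes if its fibres at all geometric points vanish. So it suffices to treat a Hecke functor at one point $x$, with kernel $\mathcal S$ supported on a Schubert variety $\mathrm{Gr}^{\le\lambda}$.

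Let $F\in\mathcal K_{\mathbb O}$, and let $(\mathcal P,\psi)$ be a datum for an orbit $\ge\mathbb O$. Trivialize $\mathcal P$ on the disc at $x$. Let $B_n$ classify $V_{\mathcal P}$-torsors trivialized along $nx$. For large $n$, regluing gives a map
$$B_n\times\mathrm{Gr}^{\le\lambda}\to\mathrm{Bun}_G.$$
Pull back $F$, tensor with $e^{-\psi}$, and push forward to $\mathrm{Gr}^{\le\lambda}$. Up to a shift, the coefficient of $\mathcal S\star F$ is the pairing of the result with $\mathcal S$. We show that the result has zero fibre at every geometric point $g$.

By the Iwasawa decomposition, we may take $g\in P((t))$. Let $\mathcal P^g$ be the reglued $P$-bundle. Enlarging $n$ only shifts the fibre. For large $n$, the map $B_n\to\mathrm{Bun}_G$ at $g$ factors through a map $B_n\to\mathrm{Bun}_{V_{\mathcal P^g}}$. The fibres of this map are affine spaces, homogeneous under $gV[[t]]g^{-1}$.

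If $\psi$ has a pole on $\mathcal P^g$, it transforms along these fibres by a nontrivial additive character, and the integral is zero. Otherwise the integral is a shift of $\mathrm{coeff}_{\mathcal P^g,\psi}(F)=0$. ∎

**Proof of (c)⇒(b).** Let $F\in\mathcal K_{\mathbb O}$. For a geometric point $\sigma:\mathrm{Spec}\,k'\to\mathrm{LS}_{\check G}$, put $F_\sigma=\sigma_*k'\otimes F$, viewed as a D-module over $k'$. By Lemma 8, it lies in the category $\mathcal K_{\mathbb O}$ over $k'$.

The object $F_\sigma$ is a Hecke eigensheaf, so it lies in $\mathrm{Shv}_{\mathrm{Nilp}}$ [AGKRRV, §§14.4–14.5]. By the case of Theorem A already proved,
$$\sigma_*k'\otimes\Gamma_{d(\mathbb O)}F=\Gamma_{d(\mathbb O)}F_\sigma=0 .$$

The objects $\sigma_*k'$ generate $\mathrm{QCoh}(\mathrm{LS}_{\check G})$ under colimits and shifts. Indeed, $\mathrm{LS}_{\check G}$ is the quotient by the reductive group $\check G$ of a quasi-smooth space of finite type, where residue fields generate by Noetherian induction. Hence $\Gamma_{d(\mathbb O)}F=0$. This completes the proof of Theorem A. ∎

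**Remark 9.** Lysenko defines coefficients using $*$-pullback and compactly supported cohomology. On a coherent holonomic module, his coefficient is dual to ours applied to the Verdier dual module, up to the sign of $\psi$. Verdier duality preserves singular support. His functors also have finite amplitude and commute with colimits. So §§7.1–7.2 apply to them unchanged, and Theorem A holds on $\mathrm{Shv}_{\mathrm{Nilp}}$ with either normalization.
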